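\documentclass[11pt]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\erf}{erf}

\title{Exponential periods off the real axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Siegel--Shidlovskii theorem is expected to extend to exponential integrals and to Borel sums of divergent arithmetic series. We prove half of this expectation at every algebraic point outside finitely many explicit lines through the origin. If a real solution of an $E$-system has transcendence degree $t$ over the field generated by powers, the logarithm and exponentials, then its value at such a point has transcendence degree at least $(t-1)/2$. For the error function, the incomplete gamma function and the Borel sums of Hankel's series, we obtain full algebraic independence. The proof compares the values at two complex conjugate points.
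\end{abstract}

\maketitle

\section*{Introduction and overview}

By the Siegel--Shidlovskii theorem \cite{Shid}, $E$-functions that solve a linear differential system keep their transcendence degree when evaluated at a non-zero, non-singular algebraic point. The integrals that produce $E$-functions in geometry are usually not $E$-functions themselves. Fres\'an and Jossen \cite{FJ} found their non-hypergeometric $E$-functions $E_0$ and $E_2$ in the decomposition
\[
\int_\R e^{-z(x^4-x^2+x)}dx=\tfrac12\Gamma(\tfrac14)z^{-1/4}E_0(z)+\tfrac12\Gamma(-\tfrac14)z^{1/4}E_2(z).
\]
The theorem applies to $E_0$ and $E_2$, but the gamma values keep it from applying to the integral. The same happens for Laplace transforms of $G$-functions, that is, for Borel sums of divergent arithmetic series. By Andr\'e's work \cite{Andre}, all these functions solve $E$-operators. They are therefore linear combinations of functions $z^a\log(z)^bF(z)$, with $F$ an $E$-function and with coefficients that are in general transcendental. The exponential period conjecture \cite{FJbook} and the conjectures of Fischler and Rivoal on Borel sums \cite{FR} lead to the following question.

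\medskip
\emph{How much of the algebraic independence of such functions survives at a given algebraic point?}
\medskip

The known unconditional approach, used by Mahler \cite{Mahler} and Rivoal \cite{Rivoal}, applies the Siegel--Shidlovskii theorem to the series $F$ and gives up one unit of transcendence degree for each unknown coefficient. Its conclusions are typically alternatives. For example, Rivoal shows in essence that two of the three numbers $e^\alpha$, $\Gamma(a)$, $\Gamma(a,\alpha)$ are algebraically independent, which leaves open whether the last one is transcendental. When there are as many unknown coefficients as functions, this count says nothing about the values themselves. Proofs of Schanuel's conjecture and of the period conjecture for classical periods have recently been announced by OpenAI; see \cite{Lawton, Xiang} for accounts. As reported there, these statements do not cover the functions considered here, and we do not use them.

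Our bound does not depend on the number or the nature of the coefficients. An \emph{$E$-system} is a first-order system equivalent on $\Gm$ to an $E$-operator. A solution is \emph{real} if its entries are real on the positive real axis. We write $K$ for the field generated over $\C$ by $\log z$, the powers $z^a$ with $a\in\Q$, and the exponentials $e^{sz}$ with $s\in\Qb$.

\medskip
\noindent\textbf{Theorem.} \emph{Let $y$ be a real solution of an $E$-system, and let $t$ be the transcendence degree of its entries over $K$. There is a finite set $\Sigma$ such that
\[
\operatorname{trdeg}_\Q\Q(y(\alpha))\geqslant\frac{t-1}2
\]
holds for every $\alpha\in\Qb^\times$ with $\alpha/\overline\alpha\notin\Sigma$. If the system has finite monodromy, the bound improves to $t/2$.}
\medskip

One can take for $\Sigma$ the set of quotients of non-zero differences between the singularities of the Fourier transform. For example, at least two of the numbers
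\[
\int_\R x^je^{-(1+i)(x^4-x^2+x)}dx\qquad(j=0,1,2)
\]
are algebraically independent. Theorem \ref{main} treats several points at once, and shows that nothing is lost when the coefficients involve only one transcendental number and there are no logarithms. This yields statements of Lindemann--Weierstrass type.

\medskip
\noindent\textbf{Corollary.} \emph{The values of the error function at distinct algebraic points of the open first quadrant are algebraically independent over the field generated by $\pi$ and all $e^s$ with $s\in\Qb$.}
\medskip

These results fall short of the conjectures. The general bound is half of the expected one, and it says nothing at positive real points, where the Gompertz constant lives. No new Diophantine construction is involved either: the only arithmetic input besides Andr\'e's theory is the Siegel--Shidlovskii theorem. For arbitrary real solutions, however, neither the loss nor the restriction on $\alpha$ can be avoided; see \ref{sharp}.

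Here is the idea. The vectors $y(\alpha z)$ and $y(\overline\alpha z)$ involve the same unknown coefficients, so one is obtained from the other by a matrix in which these coefficients no longer appear. A Galois-theoretic argument in the manner of Kolchin \cite{Kolchin} shows that the two vectors are nevertheless algebraically independent over $K$. It uses the grading by exponents at infinity, which is also the main tool of \cite{FJ}. A specialisation lemma then shows that, of their $2t$ units of transcendence degree, at most $t+1$ are lost at $z=1$. Finally, the two values are complex conjugate, so each carries at least half of what remains. Complex conjugation has been used in a similar spirit for the exponential function, notably by Diaz \cite{Diaz}.

\section{$E$-systems and their roots}

In this section, we attach a finite set of algebraic numbers to an $E$-system. We show that it controls the algebraic relations between rescaled solutions.

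\begin{para}
All functions are meromorphic functions on the universal cover of $\C^\times$. A point of this cover is a non-zero complex number together with a logarithm, and we call it algebraic if the number is. Points can be multiplied and conjugated, and $1$ denotes the point with logarithm $0$. By the reflection principle, a real solution satisfies $y(\overline\alpha)=\overline{y(\alpha)}$.

We write $\td(u/F)$ for the transcendence degree over a field $F$ of a family $u$. Besides $K$, we use the fraction field $\EE$ of the ring of $E$-functions and the fields
\[
k=\Qb(z,\,e^{sz}\mid s\in\Qb)\subseteq K\cap\EE,\qquad\LL=\Qb(e^s\mid s\in\Qb)\subseteq\C.
\]
\end{para}

\begin{para}
Precisely, an \emph{$E$-system} is a system $y'=Ay$, with $A$ a square matrix over $\Qb[z,z^{-1}]$, whose differential module is of type $E$ in the sense of \cite[\S2]{FJ}. We use the following results of Andr\'e \cite[\S4]{Andre}, as presented in \cite[\S\S1--2]{FJ}.
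\begin{enumerate}
\item Companion systems of $E$-operators are $E$-systems. So are direct sums of $E$-systems and their pullbacks by $z\mapsto\beta z$ for $\beta\in\Qb^\times$. Every $E$-function is annihilated by an $E$-operator.
\item An $E$-system has a fundamental matrix $Y=H(z)z^B$. The entries of $H$ are $E$-functions divided by a power of $z$, and $B$ is a matrix over $\Qb$ with rational eigenvalues. The monodromy is finite exactly when $B$ is diagonalisable.
\item Over $\C(\!(1/z)\!)$, an $E$-system is a direct sum of regular singular systems twisted by exponentials $e^{sz}$ with $s\in\Qb$.
\end{enumerate}
We call the numbers $s$ in (3) the \emph{exponents}. Up to sign, they are the finite singularities of the Fourier transform.

For a solution $y$ and an algebraic point $\beta$, set $y_\beta(z)=y(\beta z)$. Since $y$ is $Y$ times a constant vector, (2) gives
\begin{equation}\label{transfer}
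y_\beta=H(\beta z)\,\exp\bigl((\log\beta-\log\alpha)B\bigr)\,H(\alpha z)^{-1}\,y_\alpha
\end{equation}
for algebraic points $\alpha$ and $\beta$. The two outer matrices have entries in $\EE$. The entries of the middle one are polynomials in $\log\beta-\log\alpha$ over $\Qb$. They are algebraic numbers if the monodromy is finite.
\end{para}

\begin{para}\label{roots}
Call a Picard--Vessiot extension $F$ of $\C(z)$ \emph{admissible} if it is contained in the field generated by the solutions of some $E$-system. A representation $V$ of $G=\Gal(F/\C(z))$ corresponds to a subquotient of a tensor construction on that system. This is a connection on $\Gm$ which is regular singular with rational exponents at $0$ and has a decomposition as in (3) at infinity.

Choose an embedding of $F$ into the universal Picard--Vessiot field of $\C(\!(1/z)\!)$; see \cite[\S3.2]{vdPS}. It identifies $V$ with the space of formal solutions at infinity, and gives a grading $V=\bigoplus V_s$ by exponents. This grading is compatible with morphisms, duals and tensor products.

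The \emph{roots} of $F$ are the non-zero degrees occurring in the adjoint representation $\operatorname{Lie}(G)$. They form a finite set $R(F)$, which does not depend on the embedding. The roots of an $E$-system are those of its Picard--Vessiot field. They are differences of exponents, because $\operatorname{Lie}(G)$ consists of endomorphisms of the solution space.

Restriction to a Picard--Vessiot subfield is surjective on Galois groups, and the group of a compositum embeds into the product of the groups. Hence
\begin{equation}\label{functorial}
R(F_0)\subseteq R(F)\ \text{ if }F_0\subseteq F,\qquad R(F'F'')\subseteq R(F')\cup R(F'').
\end{equation}
The field $K$ is the union of the admissible fields $K_0$ generated over $\C(z)$ by finitely many of the functions $\log z$, $z^a$, $e^{sz}$. These have commutative Galois groups, and so have no roots.
\end{para}

\begin{lem}\label{noroots}
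An admissible field without roots is contained in $K$.
\end{lem}

\begin{proof}
Let $F$ be such a field, and let $V$ be a faithful representation of its Galois group $G$. The Lie algebra of $G$ lies in the degree zero part of $\End(V)$. Thus the identity component $G^\circ$ preserves each $V_s$. The fixed field of $G^\circ$ is a finite extension of $\C(z)$ unramified over $\Gm$, hence equal to $\C(z^{1/d})$ for some $d$.

Over this field, the connection attached to $V$ splits into summands with solution spaces $V_s$. After twisting by $e^{-sz}$, each summand becomes a connection on $\Gm$, in the coordinate $z^{1/d}$, with regular singularities at $0$ and $\infty$ and rational exponents. Its solutions are therefore rational expressions in $\log z$ and rational powers of $z$. Since $V$ is faithful, the solutions of the untwisted summands generate $F$ over $\C(z^{1/d})$. Hence $F\subseteq K$.
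\end{proof}

\begin{prop}\label{independence}
Let $y$ be a solution of an $E$-system with set of roots $R$, and set $t=\td(y/K)$. Let $\beta_1,\dots,\beta_q$ be algebraic points such that the sets $\beta_1R,\dots,\beta_qR$ are pairwise disjoint. Then
\[
\td(y_{\beta_1},\dots,y_{\beta_q}/K)=qt.
\]
\end{prop}

\begin{proof}
The substitution $z\mapsto\beta z$ is an automorphism of the field of meromorphic functions on the universal cover, and it preserves $K$. Thus $\td(y_{\beta_i}/K)=t$ for each $i$. The field $F_i=\C(z)(Y(\beta_iz))$ is admissible, with set of roots $\beta_iR$. Set $F'=F_1\cdots F_{q-1}$ and $F''=F_q$. By induction on $q$, it suffices to show that $F'K$ and $F''K$ are algebraically independent over $K$.

For $K_0$ as in \ref{roots}, the intersection $F'K_0\cap F''K_0$ is a Picard--Vessiot extension of $\C(z)$, hence admissible. By \eqref{functorial}, its roots lie in $R(F')\cap R(F'')$, which is empty. Lemma \ref{noroots} shows that it is contained in $K$. Taking the union over all $K_0$ gives $F'K\cap F''K=K$.

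Now $F'F''K$ is a Picard--Vessiot extension of $K$. In its Galois group, the subgroups fixing $F'K$ and $F''K$ are closed, normal, and intersect trivially. Their product is closed and has fixed field $K$, so it is the whole group. The group is therefore $\Gal(F'K/K)\times\Gal(F''K/K)$. Comparing dimensions shows that the transcendence degrees of $F'K$ and $F''K$ over $K$ add up.
\end{proof}

\section{Specialising transcendence degrees}

In this section, we bound the transcendence degree that a family of functions can lose at $z=1$ by its transcendence degree over the $E$-functions. The first step is a form of the familiar fact that a differential module has the same rank at all points of a Zariski dense trajectory.

\begin{lem}\label{special}
Let $S\subseteq T$ be finitely generated $\Qb$-algebras of functions holomorphic at $1$, both stable under $d/dz$. Let $S(1)\subseteq T(1)$ be their rings of values at $1$. Then the transcendence degrees of the fraction fields satisfy
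\[
\td(T(1)/S(1))\leqslant\td(T/S).
\]
\end{lem}

\begin{proof}
Choose generators $b=(b_1,\dots,b_q)$ of $T$ over $S$, and let $J\subseteq S[X_1,\dots,X_q]$ be their ideal of relations. Write $\partial_i=\partial/\partial X_i$. By the Jacobian criterion in characteristic zero, the gradients $(\partial_iP(b))_i$ of the elements $P\in J$ span a space of dimension $j=q-\td(T/S)$ over the fraction field of $T$. We may assume $j\geqslant1$. Let $I\subseteq T$ be the ideal generated by the $j\times j$ minors of all matrices whose rows are $j$ such gradients. It is non-zero.

We claim that $I$ is stable under $d/dz$. Choose $V_i\in S[X]$ with $b_i'=V_i(b)$. Extend $d/dz$ to a derivation $D$ of $S[X]$ by $DX_i=V_i$. Then $D$ preserves $J$, and
\[
\frac d{dz}\bigl(\partial_iP(b)\bigr)=\partial_i(DP)(b)-\sum_l\partial_iV_l(b)\,\partial_lP(b).
\]
So the derivative of the gradient of $P$ is the gradient of $DP$, minus the image of the gradient of $P$ under a fixed endomorphism of $T^q$. Leibniz's rule, applied to the exterior product of $j$ gradients, proves the claim.

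A non-zero holomorphic function has some derivative that does not vanish at $1$. Hence one of the minors generating $I$ does not vanish at $1$. Evaluate at $1$ the coefficients of the corresponding $j$ elements of $J$. This gives $j$ relations for $b(1)$ over $S(1)$ with linearly independent gradients, and therefore $\td(T(1)/S(1))\leqslant q-j$.
\end{proof}

\begin{prop}\label{loss}
Let $u$ be a finite family of functions holomorphic at $1$ such that $\Qb[z,z^{-1},u]$ is stable under $d/dz$. Then
\[
\td(u(1)/\LL)\geqslant\td(u/k)-\td(u/\EE).
\]
\end{prop}

\begin{proof}
For a finite family $v$, set $\tau(v)=\td(v/\Qb(z))$ and $\sigma(v)=\td(v(1)/\Qb)$. The Siegel--Shidlovskii theorem states that $\sigma(v)=\tau(v)$ whenever $v$ is a vector of $E$-functions solving a linear system over $\Qb(z)$ with no pole at $1$.

Choose a finite family $e$ of exponentials $e^{sz}$ and a finite family $f\supseteq e$ of $E$-functions such that
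\[
\sigma(u,e)-\sigma(e)=\td(u(1)/\LL),\qquad\tau(u,f)-\tau(f)=\td(u/\EE).
\]
After adding finitely many derivatives, we may assume that $f$ solves an $E$-system. Then $\sigma(f)=\tau(f)$ and $\sigma(e)=\tau(e)$. Lemma \ref{special}, applied to $S=\Qb[z,z^{-1},u,e]$ and $T=S[f]$, gives
\[
\sigma(u,f)-\sigma(u,e)\leqslant\tau(u,f)-\tau(u,e).
\]
Since $\sigma(u,f)\geqslant\sigma(f)=\tau(f)$, we deduce
\[
\sigma(u,e)-\sigma(e)\geqslant\bigl(\tau(u,e)-\tau(e)\bigr)-\bigl(\tau(u,f)-\tau(f)\bigr).
\]
The first bracket is at least $\td(u/k)$, and the second equals $\td(u/\EE)$.
\end{proof}

\section{Conjugate points}

We now apply the two propositions to a set of points that is stable under complex conjugation. The theorem of the introduction follows from parts (1) and (2) below with $p=1$.

\begin{thm}\label{main}
Let $y$ be a real solution of an $E$-system with set of roots $R$, and set $t=\td(y/K)$. Let $\alpha_1,\dots,\alpha_p$ be algebraic points such that the $2p$ sets
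\[
\alpha_1R,\ \dots,\ \alpha_pR,\ \overline\alpha_1R,\ \dots,\ \overline\alpha_pR
\]
are pairwise disjoint. Let $v$ be the family of all entries of $y(\alpha_1),\dots,y(\alpha_p)$.
\begin{enumerate}
\item In all cases, $\td(v/\LL)\geqslant pt-\frac12(t+2p-1)$.
\item If the monodromy is finite, then $\td(v/\LL)\geqslant pt-\frac12t$.
\item Let $c$ be a finite family of real numbers. Suppose that the entries of $y$ are $\Qb(c)$-linear combinations of functions $z^aF(z)$, with $a\in\Q$ and $F$ an $E$-function. Then $\td(v/\LL(c))\geqslant pt-\frac12\td(c/\Q)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\beta_1,\dots,\beta_{2p}$ be the points $\alpha_i$ and $\overline\alpha_i$. Set $u=(y_{\beta_1},\dots,y_{\beta_{2p}})$ and $u_1=y_{\beta_1}$. Since $y$ is real, $u(1)=(v,\overline v)$. Complex conjugation preserves $\LL$, so $v$ and $\overline v$ have the same transcendence degree over it. Hence
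\begin{equation}\label{half}
2\td(v/\LL)\geqslant\td(u(1)/\LL),
\end{equation}
and the same holds with $\LL(c)$ in place of $\LL$.

Proposition \ref{independence} gives $\td(u/K)=2pt$, and thus $\td(u/K(u_1))=(2p-1)t$. As $k\subseteq K$, it follows that
\[
\td(u/k)\geqslant\td(u_1/k)+(2p-1)t.
\]
Set $\lambda=0$ if the monodromy is finite, and $\lambda=2p-1$ otherwise. By \eqref{transfer}, the family $u$ lies in the field obtained from $\EE(u_1)$ by adjoining $\lambda$ numbers of the form $\log\beta_i-\log\beta_1$. As $k\subseteq\EE$, it follows that
\[
\td(u/\EE)\leqslant\td(u_1/k)+\lambda.
\]
The unknown quantity $\td(u_1/k)$ cancels in Proposition \ref{loss}, which yields
\[
\td(u(1)/\LL)\geqslant(2p-1)t-\lambda.
\]
Together with \eqref{half}, this proves (1) and (2).

For (3), apply Proposition \ref{loss} to the family $(u,c)$, viewing $c$ as constant functions. The hypothesis makes $u$ algebraic over $\EE(c)$, so $\td(u,c/\EE)=\td(c/\EE)$. Since $k(c)\subseteq K$, we also have
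\[
\td(u,c/k)\geqslant\td(c/k)+2pt\geqslant\td(c/\EE)+2pt.
\]
Therefore $\td(u(1),c/\LL)\geqslant2pt$, and so $\td(u(1)/\LL(c))\geqslant2pt-\td(c/\Q)$. We conclude by \eqref{half} over $\LL(c)$.
\end{proof}

\section{Borel sums and exponential integrals}

We end by computing $t$ and $R$ in examples. The general source of real solutions is the following. Let $g$ be a $G$-function with real coefficients that continues analytically along the positive real axis. Its Laplace transform $\int_0^\infty e^{-zx}g(x)dx$ is the Borel sum of $\sum g^{(n)}(0)z^{-n-1}$. It is real for $z>0$ and is annihilated by an $E$-operator \cite[\S4]{Andre}. Theorem \ref{main} thus applies to any finite family of such Borel sums, together with their derivatives.

\begin{cor}\label{gamma}
Set $\Gamma(a,z)=\int_z^\infty x^{a-1}e^{-x}dx$, and let $\alpha_1,\dots,\alpha_p$ be distinct algebraic numbers with positive imaginary part.
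\begin{enumerate}
\item For $a\in\Q\setminus\Z$, the numbers $\Gamma(a,\alpha_1),\dots,\Gamma(a,\alpha_p)$ are algebraically independent over $\LL(\Gamma(a))$.
\item If $a_1,\dots,a_m\in\Q\setminus\Z$ are distinct modulo $\Z$, then at least $mp-m/2$ of the $mp$ numbers $\Gamma(a_j,\alpha_i)$ are algebraically independent over $\LL$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $\Gamma(a,z)=\Gamma(a)-z^aF_a(z)$, where
\[
F_a(z)=\sum_{n\geqslant0}\frac{(-z)^n}{n!\,(a+n)}
\]
is an $E$-function. With $\vartheta=z\,d/dz$, the functions $1$ and $z^aF_a$ form a basis of solutions of the hypergeometric $E$-operator $\vartheta(\vartheta-a)+z\vartheta$. Its monodromy is finite, and its exponents are $0$ and $-1$. The Galois group fixes the line $V_0$ of constant solutions pointwise. Its Lie algebra therefore lies in $\operatorname{Hom}(V/V_0,V)$, and the only possible root is $1$. By \eqref{functorial}, the same holds for direct sums of these systems. The disjointness hypothesis of Theorem \ref{main} is satisfied, since the $2p$ numbers $\alpha_i$ and $\overline\alpha_i$ are distinct.

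The derivatives of the functions $\Gamma(a_j,z)$ lie in $K$. Suppose that these functions are algebraically dependent over $K$. By Ostrowski's theorem \cite{Kolchin}, a non-trivial complex linear combination of the $z^{a_j}F_{a_j}$ then lies in $K$. The monodromy preserves $K$ and has distinct eigenvalues on these functions, so some $z^aF_a$ lies in $K$. The Galois group of the corresponding operator is then commutative. Since it contains the exponential torus, it preserves the line $V_{-1}$. The formal solution
\[
e^{-z}z^{a-1}\sum_{n\geqslant0}(1-a)_n(-z)^{-n}
\]
spanning this line thus has a rational logarithmic derivative. This is impossible, because the series diverges.

Hence $t=m$. Statement (2) follows from Theorem \ref{main}(2). Statement (1) follows from Theorem \ref{main}(3) with $c=\Gamma(a)$, since an integer that is at least $p-\frac12$ is at least $p$.
\end{proof}

The corollary of the introduction is the case $a=\frac12$, by the identity $\erf(x)=1-\Gamma(\frac12,x^2)/\sqrt\pi$ for $\operatorname{Re}x>0$.

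\begin{para}\label{SL}
Suppose that the Galois group of an $E$-system of rank $n\geqslant2$ contains $\SL_n$. Then it still does over $K$, because $\SL_n$ is perfect and the fields $K_0$ have commutative groups. The orbit of any non-zero solution $y$ thus has dimension $n$, which means that $\td(y/K)=n$.
\end{para}

\begin{cor}\label{bessel}
Let $\nu\in\Q$ with $2\nu\notin\Z$.
\begin{enumerate}
\item For distinct algebraic numbers $\alpha_1,\dots,\alpha_p$ in the open first quadrant, the $2p$ numbers $K_\nu(\alpha_i)/\sqrt\pi$ and $K_\nu'(\alpha_i)/\sqrt\pi$ are algebraically independent over $\LL$.
\item Let $w$ be a non-zero real solution of the Bessel or modified Bessel equation of order $\nu$, such as $Y_\nu$ or $K_\nu$. Let $\alpha$ be an algebraic point with $\alpha^2\notin\R$. Then $w(\alpha)\neq0$, and $w'(\alpha)/w(\alpha)$ is transcendental.
\end{enumerate}
\end{cor}

\begin{proof}
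The operators $\vartheta^2-\nu^2\pm z^2$ define $E$-systems \cite[\S3]{FJ} with Galois group $\SL_2$ \cite{Kolchin}. So $t=2$ for every non-zero solution, and $R$ consists of two opposite numbers. The disjointness hypothesis holds in both statements. A basis of solutions is given by $z^\nu F_+$ and $z^{-\nu}F_-$, where $F_\pm$ are $E$-functions with rational coefficients and constant term $1$.

In this basis, $K_\nu/\sqrt\pi$ has the real coordinates
\[
c_\pm=\mp\frac{2^{\mp\nu}\sqrt\pi}{2\sin(\pi\nu)\,\Gamma(1\pm\nu)}.
\]
By the reflection formula, $c_+c_-=-1/(4\nu\sin\pi\nu)$ is algebraic. Theorem \ref{main}(3) with $c=c_+$ gives the lower bound $2p-\frac12$, which proves (1).

For (2), multiply $w$ by a real scalar so that one of its coordinates is $1$, and let $c$ be the other one. Theorem \ref{main}(3) shows that $w(\alpha)$ and $w'(\alpha)$ are then algebraically independent.
\end{proof}

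Up to algebraic factors and exponentials, $\Gamma(a,z)$ and $K_\nu(z)/\sqrt\pi$ are the Borel sums of
\[
\sum_{n\geqslant0}\frac{(1-a)_n}{(-z)^n}\qquad\text{and}\qquad\sum_{n\geqslant0}\frac{(\frac12+\nu)_n(\frac12-\nu)_n}{n!\,(-2z)^n}.
\]
For these two series and at the points considered, the first parts of Corollaries \ref{gamma} and \ref{bessel} thus give the full transcendence degree predicted in \cite{FR}.

\begin{cor}\label{quartic}
Let $\alpha$ be an imaginary quadratic irrationality with positive real part. At least two of the three numbers
\[
\int_\R x^je^{-\alpha(x^4-x^2+x)}dx\qquad(j=0,1,2)
\]
are algebraically independent over $\LL$.
\end{cor}

\begin{proof}
Set $f=x^4-x^2+x$. By \cite[\S5]{FJ}, the three integrals, as functions of $\alpha$, solve an $E$-system of rank three whose Galois group contains $\SL_3$. Its exponents are, up to sign, the critical values of $f$, which form a triangle that is neither degenerate nor equilateral. The solution is real and non-zero, so $t=3$ by \ref{SL}. The substitution $x\mapsto z^{-1/4}x$ in the fundamental matrix of \cite[Prop.~5.1]{FJ} shows that all solutions are meromorphic in $z^{1/4}$. The monodromy is therefore finite.

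A quotient of two roots is $\pm1$ or, up to sign, one of the six ratios $(s_i-s_j)/(s_i-s_l)$ formed from the critical values. The shape of the triangle makes these six ratios distinct. They are conjugate over $\Q$, since $f'=4x^3-2x+1$ is irreducible with a single real root and so has Galois group $\mathfrak S_3$. Hence they have degree six. The number $\alpha/\overline\alpha$ has degree at most two and differs from $\pm1$, so $\alpha R$ and $\overline\alpha R$ are disjoint. Theorem \ref{main}(2) gives the lower bound $\frac32$.
\end{proof}

\begin{para}\label{sharp}
The same system shows the limits of the method. It is defined over $\Q$, so its real solutions form a real vector space of dimension three. Vanishing of the first entry at $\alpha$ imposes two real linear conditions. Some non-zero real solution therefore has $t=3$ and a value of transcendence degree exactly two, which attains the bound of Theorem \ref{main}(2). At a positive real point, a real solution can even take the value $(1,0,0)$. To recover the missing half, or to reach the positive real axis, one has to use arithmetic properties of the coefficients that single out the integral among all real solutions.
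\end{para}

\end{document}
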